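\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mfr}{\mathcal{M}^{fr}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\GT}{\widehat{GT}}
\newcommand{\FM}{\mathrm{FM}}
\DeclareMathOperator*{\hocolim}{hocolim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
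\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A genus zero description of Deligne--Mumford compactifications]{A genus zero description of Deligne--Mumford compactifications and the Grothendieck--Teichm\"uller group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We express the modular operad of surfaces with boundary and the Deligne--Mumford modular operad as homotopy colimits of diagrams constructed from the operad of braids alone. It follows that the whole profinite Grothendieck--Teichm\"uller group acts on the profinite completions of both operads, in all genera, extending the Galois action. In particular it acts on the full Teichm\"uller tower with no relation imposed beyond Drinfeld's, and the Galois representations on the $\ell$-adic cohomology of $\M_{g,n}$ and $\Mbar_{g,n}$ extend to it.
\end{abstract}

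\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context and Motivation}
Deshmukh \cite{Des} showed that the properad of stable curves is obtained from the properad of smooth surfaces by homotopically trivializing the circle families of annuli. His theorem extends those of Drummond-Cole \cite{DC} and Oancea--Vaintrob \cite{OV}, and is motivated by Kontsevich's proposal for producing cohomological field theories from topological ones. It says that the Deligne--Mumford compactifications can be recovered by homotopy theory from the moduli of smooth surfaces of all genera. In this paper we show that genus zero is already enough. Both families of moduli spaces, with all their gluing maps, can be recovered from the little disks operad by passing to finite covers and taking homotopy colimits.

Such a description transports symmetries from genus zero to every genus, and so bears on a problem from Grothendieck's \emph{Esquisse} \cite{Gro}. The group $G_\QQ=\mathrm{Gal}(\overline\QQ/\QQ)$ acts on the \emph{Teichm\"uller tower}, formed by the profinite mapping class groupoids of all surfaces and the gluing maps between them. Drinfeld \cite{Dri} defined a group $\GT\supset G_\QQ$ by three relations coming from genus zero, and expected it to act on the whole tower. The standard constructions of such an action \cite{HLS,NS} apply to subgroups of $\GT$ cut out by further relations. We construct the action for all of $\GT$, and on the \'etale homotopy types themselves.

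\subsection{Modular operads}
We record gluing using modular operads \cite{GK}, so there is no distinction between inputs and outputs, and closed surfaces are included. The \emph{Deligne--Mumford operad} $\Mbar$ consists of the stacks $\Mbar_{g,n}$. The \emph{surface operad} $\Mfr$ consists of the moduli spaces of surfaces of negative Euler characteristic with parametrized boundary, in the model of Kimura--Stasheff--Voronov \cite{KSV}. There is a morphism $\Mfr\to\Mbar$. It comes from logarithmic geometry over $\QQ$, so $G_\QQ$ acts on its profinite completion $(\Mfr)^\wedge\to\Mbar^\wedge$. Section \ref{sec:overview} gives the definitions.

\subsection{Statements of the Theorems}
The first result is topological.

\begin{theorem}\label{thm:colim}
The morphism of modular operads $\Mfr\to\Mbar$ is the homotopy colimit of an explicit morphism of diagrams $X^{fr}\to X$. Each space in $X$ is, up to homotopy, a finite cover of a product of configuration spaces of $\CC$, divided by a free action of a finite group. The corresponding space in $X^{fr}$ is a torus bundle over it. Both diagrams can be constructed functorially from the operad of parenthesized braids.
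\end{theorem}

The precise statements are Theorem \ref{thm:precise} and Proposition \ref{prop:intrinsic}. The main result is the following.

\begin{theorem}\label{thm:GT}
The group $\GT$ acts on the morphism $(\Mfr)^\wedge\to\Mbar^\wedge$ of modular operads in profinite spaces. It also acts on each $\M_{g,n}^\wedge$, compatibly with the map to $\Mbar_{g,n}^\wedge$. These actions have the following properties.
\begin{enumerate}
\item Their restrictions to $G_\QQ$ are the Galois actions on \'etale homotopy types.
\item The induced outer action on $\widehat\pi_1(\M_{0,n})$ is the one coming from Drinfeld's action on braid groups. In particular the action on $(\Mfr)^\wedge$ is faithful.
\end{enumerate}
\end{theorem}

Write $\lambda\colon\GT\to\widehat\ZZ^\times$ for the usual extension of the cyclotomic character.

\begin{corollary}\label{cor:tower}
The Galois action on the Teichm\"uller tower of all genera extends to a faithful action of $\GT$. An element $\sigma$ sends every Dehn twist to a conjugate of its $\lambda(\sigma)$-th power.
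\end{corollary}

\begin{corollary}\label{cor:cohomology}
For $2g-2+n>0$ and every prime $\ell$, the representations of $G_\QQ$ on $H^*(\M_{g,n};\ZZ_\ell)$ and $H^*(\Mbar_{g,n};\ZZ_\ell)$ extend to continuous representations of $\GT$. These respect cup products, the symmetric group actions, and pullback along all gluing maps.
\end{corollary}

Corollary \ref{cor:cohomology} is not a formal consequence of Corollary \ref{cor:tower}. Even for $\M_{g,n}$, such a deduction would use goodness of mapping class groups in the sense of Serre, which to our knowledge is open for $g\geq3$.

\begin{remark}
We do not prove that $\GT$ exhausts the automorphisms of $(\Mfr)^\wedge$, and we do not compare our action with the explicit formulas of \cite{HLS,NS}.
\end{remark}

\subsection{Relation to earlier work}
In genus zero, Horel \cite{Hor} identified $\GT$ with the homotopy automorphisms of the profinite little disks operad. Boavida de Brito, Horel and Robertson \cite{BHR} treated the framed operad, and obtained an action on the genus zero Deligne--Mumford operad from \cite{DC}. In higher genus, Hatcher--Lochak--Schneps \cite{HLS} and Nakamura--Schneps \cite{NS} constructed the actions of subgroups mentioned above. Basualdo Bonatto and Robertson \cite{BR} study Galois actions on a modular operad of surfaces by way of a higher genus Grothendieck--Teichm\"uller group. A preprint of Boggi \cite{Bog} gives outer actions of $\GT$ on profinite mapping class groups by group-theoretic methods, and so overlaps with Corollary \ref{cor:tower}. We know of no earlier action of $\GT$ on the higher genus \'etale homotopy types or their operadic structure.

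Several ideas in the proof have precedents. Bianchi \cite{Bia} showed that individual moduli spaces of smooth surfaces with boundary are homotopy equivalent to Hurwitz spaces in which branch points may collide. Our removal of the choice of a function is an elementary relative of Gaitsgory's contractibility of spaces of rational maps \cite{Gai}. Enriquez \cite{Enr} showed that Ihara's relations coming from the covers $z\mapsto z^n$ hold throughout $\GT$. Finally, we work with curves having a pole on every irreducible component, which is the condition defining the partial compactification of \cite{Des} with poles in place of outputs. The passage from $X^{fr}$ to $X$ is the counterpart of the trivialization of annuli there. The theorems of these four papers are not used below.

\subsection{Outline of the paper}
Section \ref{sec:overview} fixes conventions and lists the results we quote. In Section \ref{sec:functions} we equip stable curves with a meromorphic function, and show that this is a contractible choice. In Section \ref{sec:covers} we resolve the resulting spaces by finite covers of configuration spaces. In Section \ref{sec:GT} we describe this resolution in terms of braids and construct the action. Section \ref{sec:galois} contains the comparison with the Galois action and the proofs of the corollaries.

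\section{An Overview of the Operads}\label{sec:overview}

\subsection{Modular operads of curves}
An \emph{aggregate} $\Gamma$ consists of a finite set $V$ of vertices, a genus $g_v$ for each vertex, and a finite set $\Lambda\to V$ of legs, with $2g_v-2+|\Lambda_v|>0$ for all $v$. A morphism $\Gamma\to\Gamma'$ consists of
\begin{itemize}
\item a subset $W\subset V$ and a set of disjoint pairs of legs over $W$, which together form a graph, and
\item an isomorphism of $\Gamma'$ with the aggregate formed by the connected components of this graph, with their total genera and unpaired legs.
\end{itemize}
Call this category $\GG$. A \emph{modular operad} in an $\infty$-category with finite products is a functor from $\GG$ such that the morphisms retaining a single vertex exhibit its value on $\Gamma$ as the product of its values on the vertices.

Put $\Mbar(\Gamma)=\prod_v\Mbar_{g_v,\Lambda_v}$. We view a point as a stable curve whose connected components are labeled by $V$, and call its marked points legs. An \emph{angle} at a node is a ray in the tensor product of the two tangent lines. Equivalently, it is an orientation reversing isometry between the two circles of tangent directions. Let $\Mfr(\Gamma)$ be the stack of curves in $\Mbar(\Gamma)$ with an angle at every node and a tangent direction at every leg. Directions at two legs determine an angle at the node obtained by gluing them, so $\Mfr\to\Mbar$ is a morphism of modular operads.

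The stack $\Mfr_{g,n}$ is an orbifold with corners, and is a classifying space for the mapping class group of a genus $g$ surface with $n$ boundary components \cite{KSV}. It is the Kato--Nakayama space of $\Mbar_{g,n}$ for the log structure given by the boundary divisor and by the tangent lines at the legs with their zero sections. The gluing maps are morphisms of log stacks over $\QQ$. The \emph{Teichm\"uller tower} is the modular operad of profinite fundamental groupoids of $\Mfr$.

\subsection{Homotopy types and completions}
We regard spaces and topological stacks as sheaves of $\infty$-groupoids on the site of manifolds, by means of continuous maps. We use the following facts.
\begin{enumerate}
\item[(H1)] The homotopy type of a sheaf preserves colimits. A map of sheaves is an equivalence if it is one on germs at $0\in\RR^m$ for all $m$ \cite{ADH}.
\item[(H2)] A proper map between Euclidean neighborhood retracts with nonempty contractible fibers is a homotopy equivalence \cite{Lac}.
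\item[(P1)] Profinite completion of spaces is a left adjoint, so it preserves colimits \cite[Appendix E]{Lur}. It preserves finite products of CW complexes with finitely many cells in each dimension \cite{Hai}.
\item[(P2)] A group $\pi$ commensurable with an iterated extension of finitely generated free groups is good, which means that $(B\pi)^\wedge\simeq B\widehat\pi$. An extension of such a group by a finitely generated group remains exact after completion \cite[I.2.6]{Ser}.
\item[(P3)] Fix $\overline\QQ\subset\CC$. The profinite Kummer \'etale homotopy type of a fine saturated log scheme of finite type over $\overline\QQ$ is naturally the completion of its Kato--Nakayama space \cite{KN,CSST}. By \'etale descent the same holds for Deligne--Mumford stacks.
\end{enumerate}
An \emph{action} of a group on an object of an $\infty$-category is a functor from the classifying space of the underlying discrete group. Continuity is addressed in Section \ref{sec:galois}.

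\subsection{Configuration spaces and braids}\label{subsec:braids}
For a finite set $A$, let $\mathbb A^1[A]$ be the Fulton--MacPherson space of the affine line with its divisorial log structure. It parametrizes trees of rational curves marked by $A$, with a root component identified with $\PP^1$. Its Kato--Nakayama space $\FM(A)$ is a manifold with corners. It has interior $\mathrm{Conf}_A(\CC)$, is proper over $\CC^A$, and carries a free action of the symmetric group.

Let $E$ be the Fulton--MacPherson model of the little disks operad, with $E(\varnothing)$ a point. Composition with this point forgets a marking. There is a homotopy equivalence $\FM\to E$ of right $E$-modules. The fundamental groupoid of $E$ is equivalent to the operad $\bP$ of parenthesized braids. We use the standard operadic description of $\GT$ and of the inclusion $G_\QQ\subset\GT$ \cite{Dri,Iha,IM,Fre}. See \cite{Vai} for the logarithmic point of view.
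\begin{enumerate}
\item[(GT1)] $\GT$ is the group of automorphisms of the operad $\widehat\bP$ which fix objects. It acts on $\pi_1\widehat\bP(2)=\widehat\ZZ$ by $\lambda$. Its outer action on $\widehat\pi_1(\M_{0,4})$ is faithful.
\item[(GT2)] $\widehat\bP(A)$ is the Kummer \'etale fundamental groupoid of $\mathbb A^1[A]_{\overline\QQ}$ at rational tangential base points. The operad structure is induced by inclusions of boundary strata and forgetful maps. The resulting action of $G_\QQ$ on $\widehat\bP$ is the restriction of that of $\GT$.
\end{enumerate}

\section{From curves with a function to the Deligne--Mumford operad}\label{sec:functions}

\subsection{The spaces $\F$}
Let $\TT_\Gamma$ be the category whose objects are diagrams of finite sets $I\hookrightarrow J\to V$. A morphism $(I,J)\to(I',J')$ is a pair of injections $I\to I'$ and $J'\to J$ over $V$ such that $I\to I'\to J'\to J$ is the given inclusion.

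\begin{definition}\label{def:F}
Let $\F(\Gamma,I,J)$ be the moduli stack of triples $(C,x,f)$ as follows.
\begin{enumerate}
\item $C\in\Mbar(\Gamma)$, and $x$ is a collection of distinct smooth points indexed by $J$. They avoid the legs and lie on the connected components prescribed by $J\to V$.
\item $f\in H^0(C,\OO(x(I)))$ is nonconstant on every irreducible component.
\item $f$ takes the same value at all the legs.
\end{enumerate}
Put $\F^{fr}=\F\times_{\Mbar}\Mfr$.
\end{definition}

The residue of $f$ at a point of $x(I)$ may vanish. However, every irreducible component contains a simple pole, at which $1/f$ is a local coordinate. Thus triples have no automorphisms, and $\F(\Gamma,I,J)$ is a separated algebraic space over $\QQ$.

Forgetting points and enlarging $I$ make $\F(\Gamma,-,-)$ a functor on $\TT_\Gamma$. A morphism of $\GG$ acts by discarding connected components, together with the points on them, and gluing legs. The function descends to the glued curve by (3). So $\F$ and $\F^{fr}$ are functors on the Grothendieck construction of $\Gamma\mapsto\TT_\Gamma$, and their colimits over $\TT_\Gamma$ are functors on $\GG$.

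\begin{proposition}\label{prop:functions}
The natural maps
\[
\hocolim_{\TT_\Gamma}\F(\Gamma,I,J)\to\Mbar(\Gamma),\qquad
\hocolim_{\TT_\Gamma}\F^{fr}(\Gamma,I,J)\to\Mfr(\Gamma)
\]
are weak equivalences.
\end{proposition}

We give the proof for $\Mbar$. For $\Mfr$, pull back every stack in it along $\Mfr(\Gamma)\to\Mbar(\Gamma)$.

\subsection{Adding points}
Let $Y$ be $\Mbar(\Gamma)$ or one of the spaces $\F(\Gamma,I,J)$, and fix $N\geq1$. For $(K,L)\in\TT_\Gamma$, let $Y_N(K,L)$ parametrize a point of $Y$ together with further distinct smooth points of its curve, indexed by $L$. We require that they avoid the existing markings, lie on the prescribed connected components, and that every irreducible component contains at least $N$ points of $K$.

\begin{lemma}\label{lem:points}
The map $\hocolim_{\TT_\Gamma}Y_N(K,L)\to Y$ is a weak equivalence.
\end{lemma}

\begin{proof}
By (H1) it suffices to show that the fiber of the colimit over a germ $(\RR^m,0)\to Y$ is contractible. Consider germs of sections of the corresponding family of curves. Let $Q$ be the poset of finite sets of such germs whose values at $0$ are distinct, smooth and unmarked, with at least $N$ on each irreducible component. These conditions persist near $0$.

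The fiber is the nerve of the category of elements of a functor to sets. That category is equivalent to the poset of pairs $K\subset L$ in $Q$, ordered by enlarging $K$ and shrinking $L$. This is the twisted arrow category of $Q$, so it has the homotopy type of $Q$. Given finitely many elements of $Q$, choose $L_0\in Q$ whose values at $0$ differ from all of theirs. The inclusions $L\subset L\cup L_0\supset L_0$ contract this finite subposet inside $Q$. Hence $Q$ is contractible.
\end{proof}

\subsection{Proof of Proposition \ref{prop:functions}}
Write $Z$ for the homotopy colimit. Let $\F_N(I,J)\subset\F(\Gamma,I,J)$ be the open locus where each irreducible component contains at least $N$ points of $I$, and let $Z_N$ be its homotopy colimit.

We first show that $Z_N\to\Mbar(\Gamma)$ is highly connected. Choose $N_0$ greater than the total degree of $\omega_C(\Lambda)$, and suppose $N\geq N_0+c+1$. Let $D$ be a set of at most $c+1$ smooth unmarked points. Then $\omega_C(\Lambda+D-x(I))$ has negative degree on every irreducible component, so by Serre duality
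\[
H^1\big(C,\OO(x(I)-\Lambda-D)\big)=0.
\]
Sections of $\OO(x(I))$ can therefore take arbitrary values on $\Lambda\cup D$. It follows that the functions satisfying Definition \ref{def:F}(3) form a vector bundle over $\Mbar(\Gamma)_N(I,J)$. It also follows that those which are constant on some irreducible component have complex codimension at least $c$ in every fiber. They form a closed algebraic subset, whose complement is $\F_N(I,J)$. By general position $\F_N(I,J)\to\Mbar(\Gamma)_N(I,J)$ is $(2c-1)$-connected. Homotopy colimits preserve connectivity, so by Lemma \ref{lem:points} the map $Z_N\to\Mbar(\Gamma)$ is $(2c-1)$-connected.

Next we show that $Z$ is a homotopy retract of $Z_N$ over $\Mbar(\Gamma)$. Put
\[
Z^+=\hocolim_{(I,J),(K,L)}\F(\Gamma,I,J)_N(K,L).
\]
Forgetting $L$ gives a map $r\colon Z^+\to Z$, which is an equivalence by Lemma \ref{lem:points}. Regarding $f$ as a section of $\OO(x(I\sqcup K))$ gives a map $s\colon Z^+\to Z_N$. The natural morphisms
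\[
(I,J)\longleftarrow(I,J\sqcup L)\longrightarrow(I\sqcup K,J\sqcup L)
\]
give a homotopy over $\Mbar(\Gamma)$ between $r$ and the composite of $s$ with $Z_N\to Z$. Hence $Z\to\Mbar(\Gamma)$ is $(2c-1)$-connected for every $c$. \qed

\section{From configuration spaces to curves with a function}\label{sec:covers}

Fix $(\Gamma,I,J)$ and write $\F=\F(\Gamma,I,J)$. We construct a simplicial space with realization equivalent to $\F$. Its simplices record successive collisions of branch points.

\subsection{Nodal covers}
For $(C,x,f)\in\F$, the sections $1$ and $f$ of $\OO(x(I))$ cut out a graph $\widetilde C\subset C\times\PP^1$. Near a point of $x(I)$, write $f=r/z+h(z)$. The graph then has equation
\[
z\,(w-h(z))=r.
\]
So $\widetilde C$ is a flat family of nodal curves. It is obtained from $C$ by attaching a copy of $\PP^1$ at each point of $x(I)$ with zero residue. The map $\widetilde C\to\PP^1$ is finite, and is \'etale over $\infty$ with fiber $I$. We call the points of $\Lambda\sqcup(J\setminus I)$ its \emph{marked points}.

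A \emph{tail} is a component of degree one with a single node and no marked point. Since $C$ is stable, the tails are exactly the attached copies of $\PP^1$, and contracting them recovers $(C,x,f)$. In this way $\F$ is identified with a locally closed subspace of a moduli space of stable maps to $\PP^1$. It consists of the finite maps with fiber $I$ over $\infty$, \'etale there, such that
\begin{enumerate}
\item[(F1)] all legs lie in one fiber, and
\item[(F2)] contracting the tails gives a curve of $\Mbar(\Gamma)$, with the points of $J$ on the prescribed connected components.
\end{enumerate}
Finiteness and (F2) are open conditions. Condition (F2) depends only on the dual graph, with its genera, degrees and labels.

A point of $\CC$ is \emph{special} for $y\in\F$ if it is the image of a ramification point, a node or a marked point. Write $\Sigma(y)$ for the set of special points. Its cardinality is bounded on $\F$ by the Riemann--Hurwitz formula.

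\subsection{Admissible covers}\label{subsec:adm}
For a finite set $A$, the pairs consisting of $y\in\F$ and a bijection $A\cong\Sigma(y)$ form a finite covering space of $\mathrm{Conf}_A(\CC)$. Indeed, such a pair amounts to a cover of $\PP^1\setminus A$ with fiber $I$ over $\infty$, together with a finite amount of labeling data. The data say which points over $A$ are marked, which are \emph{paired} to form nodes, and how the components are labeled.

This covering extends uniquely to a finite covering $\overline H(A)\to\FM(A)$. By the theory of admissible covers \cite{HM,Moc,ACV}, $\overline H(A)$ is the Kato--Nakayama space of the corresponding stack of log admissible covers over $\mathbb A^1[A]$, which is defined over $\QQ$. A point of $\overline H(A)$ is thus an admissible cover of a tree marked by $A$, with compatible angles at the nodes of the tree and at the nodes above them. We glue the paired points in its source. Projecting the tree to its root $\PP^1$ and stabilizing \cite{BM} gives a continuous map from $\overline H(A)$ to the space of stable maps.

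Let $H(A)$ be the preimage of $\F$. It is open in $\overline H(A)$ and contains the interior. Denote the resulting map by
\[
\varepsilon\colon H(A)\to\F.
\]

By a \emph{subtree} we mean the part of the target separated from $\infty$ by one of its nodes. A \emph{piece} over a subtree is a connected component of its preimage in the source. The \emph{ends} of the piece are its points over that node. A piece is \emph{collapsible} if it has arithmetic genus zero and its ends and marked points number at most two in total. The stabilized map is finite precisely when all pieces over maximal subtrees are collapsible.

Suppose the pieces over a subtree $T$ are collapsible. We can then \emph{collapse} $T$, by deleting it and its pieces and treating its node as a marking of the target. A piece with two ends becomes a pair. A piece with a marked point passes the marking to its end.

\begin{lemma}\label{lem:collapse}
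Let $T$ be any subtree of the target of a point of $H(A)$.
\begin{enumerate}
\item Every piece over $T$ is collapsible.
\item After $T$ is collapsed, the new marking of the target is special.
\end{enumerate}
\end{lemma}

\begin{proof}
A piece $P$ over $T$ lies in a piece $P'$ over a maximal subtree, so it has genus zero. Every component of the source surjects onto a component of the target. Starting at an end of $P$, we can therefore follow a chain of components toward the root until we reach an end of $P'$. Different ends of $P$ lead to different ends of $P'$, since the dual graph of $P'$ has no cycle. This proves (1).

If the new marking is not special, every piece has one end, of local degree one, and no marked point. Then every piece maps isomorphically to $T$, and no point of $A$ on $T$ is special. This is a contradiction.
\end{proof}

In particular, the positions in $\CC$ of the points of $A$ at $h\in H(A)$ are exactly the points of $\Sigma(\varepsilon(h))$. Special points stay bounded on compact subsets of $\F$, because the covers are \'etale over $\infty$. Also $\overline H(A)\to\CC^A$ is proper, and the coarse space of stable maps is Hausdorff. It follows that $\varepsilon$ is proper.

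Let $H^{fr}(A)\to H(A)$ be the torus bundle recording a direction at each leg and an angle at each pair which does not attach a tail. A collapsible piece with two ends contains a unique chain of spheres joining them. A sphere with two distinguished points canonically identifies the circles of directions at those points. So if the nodes of the chain carry angles, then the chain determines an angle at the resulting pair. In the same way, a direction at a leg is transported to the end of its piece.

These rules are the ones induced by stabilization of log curves, and they are compatible with successive collapses. A pair attaches a tail before a collapse if and only if it does so afterwards, since in both cases it cuts off an unmarked subcurve of degree one. Thus collapsing is defined on $H^{fr}$, and $\varepsilon$ lifts to a proper map $H^{fr}(A)\to\F^{fr}$.

\subsection{The simplicial space $X$}
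Let $\alpha=(A_0\twoheadrightarrow\dots\twoheadrightarrow A_p)$ be a chain of surjections of finite sets. Let $\FM(\alpha)\subset\FM(A_0)$ be the closed stratum on which each fiber of each map $A_0\to A_i$ is either a singleton or the set of markings of a subtree. Writing $A_{i-1,b}$ for the fiber over $b\in A_i$, we have
\begin{equation}\label{eq:stratum}
\FM(\alpha)\cong\FM(A_p)\times\prod_{i=1}^p\prod_{b\in A_i}E(A_{i-1,b}).
\end{equation}
Let $H(\alpha)$ be the part of $H(A_0)$ lying over $\FM(\alpha)$. Put
\[
X_p=\coprod_{[\alpha]}H(\alpha)/\mathrm{Aut}(\alpha),
\]
where the sum is over isomorphism classes of chains. Define $X_p^{fr}$ in the same way from $H^{fr}$.

Membership in $H(\alpha)$ is an open condition on the covering $\overline H(A_0)|_{\FM(\alpha)}$. It is locally constant over the interior of the stratum, where the dual graphs do not change. So $H(\alpha)$ is obtained from a union of components of this covering by removing part of the boundary, and is homotopy equivalent to that union. This gives the description of the spaces in Theorem \ref{thm:colim}.

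For $i>0$, the face $d_i$ omits $A_i$ and is induced by an inclusion of strata. The face $d_0$ collapses the subtrees given by the fibers of $A_0\to A_1$, which is possible by Lemma \ref{lem:collapse}. Degeneracies repeat a set. Collapsing in two steps agrees with collapsing at once, and does not change the stabilized map. We obtain augmented simplicial spaces $\varepsilon\colon X_\bullet\to\F$ and $\varepsilon\colon X^{fr}_\bullet\to\F^{fr}$.

\begin{proposition}\label{prop:descent}
The maps $|X_\bullet|\to\F$ and $|X_\bullet^{fr}|\to\F^{fr}$ are homotopy equivalences.
\end{proposition}

\begin{proof}
The same argument applies to both maps. The degenerate simplices form a union of components of $X_p$, so the realization is a homotopy colimit. Since $|A_0|$ is bounded, there are only finitely many nondegenerate types of chain. The realization is therefore built from finitely many manifolds with corners. The attaching maps are proper because they commute with $\varepsilon$. Hence $|X_\bullet|$ is a Euclidean neighborhood retract and is proper over $\F$. The spaces $\F$ and $\F^{fr}$ are locally semialgebraic, so they are Euclidean neighborhood retracts as well.

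The fiber over $y$ is the realization of the simplicial space $X_\bullet(y)=\varepsilon^{-1}(y)$. On $X_p(y)$, position in $\CC$ defines a locally constant surjection $A_p\to\Sigma(y)$. The points of $A_0$ with a given position form either a singleton or the markings of a maximal subtree. We can therefore append $\Sigma(y)$ to the chain without changing the admissible cover. This defines continuous maps $s\colon X_p(y)\to X_{p+1}(y)$.

Let $s(y)\in X_0(y)$ be $y$ itself, with $A_0=\Sigma(y)$. Then $d_{p+1}s=\mathrm{id}$ and $d_is=sd_i$ for $i\leq p$, and $s$ is compatible with degeneracies. For $p=0$, the identity $d_0s=s\varepsilon$ says that collapsing all maximal subtrees produces $y$. So $s$ is an extra degeneracy, and the fiber is contractible. The proposition follows from (H2).
\end{proof}

\subsection{Functoriality}\label{subsec:functoriality}
In terms of nodal covers, the structure maps of $\F$ are composites of relabelings and four operations:
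\begin{enumerate}
\item forgetting a marked point of $J\setminus I$;
\item moving such a point into $I$, by adding a trivial sheet paired with it;
\item discarding connected components;
\item pairing two legs, which lie in one fiber by (F1).
\end{enumerate}
Each operation makes sense for admissible covers. After performing it, we forget the elements of $A_0$ which are no longer special, and replace each $A_i$ by the image of what remains. This is compatible with $\varepsilon$ on the interior of $H(A_0)$, and hence everywhere by continuity. It commutes with $d_0$ because, as in Lemma \ref{lem:collapse}(2), a collapsed subtree gives a special point exactly when it contains one. The other simplicial identities are immediate. Thus $X_\bullet\to\F$ and $X^{fr}_\bullet\to\F^{fr}$ are natural in $(\Gamma,I,J)$. Propositions \ref{prop:functions} and \ref{prop:descent} now give the following.

\begin{theorem}\label{thm:precise}
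There are weak equivalences
\[
\hocolim_{\TT_\Gamma\times\Delta^{op}}X^{fr}_\bullet(\Gamma,I,J)\xrightarrow{\ \simeq\ }\Mfr(\Gamma),\qquad
\hocolim_{\TT_\Gamma\times\Delta^{op}}X_\bullet(\Gamma,I,J)\xrightarrow{\ \simeq\ }\Mbar(\Gamma),
\]
natural in $\Gamma\in\GG$ and compatible with $\Mfr\to\Mbar$.\qed
\end{theorem}

\begin{remark}\label{rmk:variants}
For a fixed $\Gamma$ we shall use two variants.
\begin{enumerate}
\item One may require $C$ to be smooth. This is an open condition on dual graphs and is preserved by $\TT_\Gamma$. The proofs are unchanged, and the colimit is $\prod_v\M_{g_v,\Lambda_v}$.
\item One may drop condition (F1), which was needed only for gluing legs. The proofs and the colimits are unchanged.
\end{enumerate}
In both cases the comparison with $X$ is, up to homotopy, an inclusion of components.
\end{remark}

\section{From braids to the action of the Grothendieck--Teichm\"uller group}\label{sec:GT}

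The spaces $X_p$ and $X_p^{fr}$ are aspherical, so the two diagrams are determined by their fundamental groupoids. We now construct these groupoids from an operad $\bQ$, which will be either $\bP$ or $\widehat\bP$. In the second case all functors are continuous, and pushouts are taken in profinite groupoids.

\subsection{Planar surfaces}
For an object $z\in\bQ(A)$, let $D_z$ be the homotopy fiber over $z$ of the forgetful functor $\bQ(A\sqcup\{*\})\to\bQ(A)$. Put $S=\bQ(\{1,*\})$. Composition defines functors $S\to D_z$ by
\[
i_a(s)=z\circ_a s\quad(a\in A),\qquad i_\infty(s)=s\circ_1z.
\]
If $z=z'\circ(z_b)_{b\in B}$, composition also defines functors $D_{z'}\to D_z\leftarrow D_{z_b}$. By associativity, they identify $i_b\colon S\to D_{z'}$ with $i_\infty\colon S\to D_{z_b}$.

For $\bQ=\bP$, the groupoid $D_z$ is the fundamental groupoid of the plane punctured at $z$. The functors above are the inclusions of its boundary circles, and of the subsurfaces obtained by cutting around the clusters $z_b$. For $\bQ=\widehat\bP$ we obtain the completions of these groupoids and functors, by (P2).

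\subsection{Decorated covers}
Let $\widetilde D$ be a finite cover of $D_z$, that is, a functor to finite sets. A \emph{cycle over $a$} is a component of $i_a^*\widetilde D$. The fundamental group of a cycle of degree $k$ is $k\cdot\pi_1S$, and we identify it with $\pi_1S$ by dividing by $k$. An \emph{angle} between two cycles is an equivalence inducing $-1$ on $\pi_1S$. This definition uses no generator of $\pi_1S$.

A \emph{decorated cover} over $z$ consists of
\begin{itemize}
\item a finite cover $\widetilde D$ of $D_z$, with an isomorphism $i_\infty^*\widetilde D\cong I\times S$ and a map $\pi_0\widetilde D\to V$;
\item an injection of $\Lambda\sqcup(J\setminus I)$ into the set of cycles;
\item a set of disjoint pairs of the remaining cycles, each pair lying over a single element of $A$.
\end{itemize}
It has a dual graph, with vertex set $\pi_0\widetilde D$ and one edge for each pair. The genus $g$ of a vertex of degree $d$ with $m$ cycles is defined by $2-2g=d(2-|A|)+m$. We require (F1) and (F2), and that over each $a\in A$ some cycle is marked, paired, or of degree greater than one.

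A \emph{framing} consists of an object of the cycle of each leg, and an angle for each pair which does not attach a tail.

Suppose $z=z'\circ(z_b)$. The \emph{pieces over $b$} are the components of $\widetilde D|_{D_{z_b}}$, joined along pairs. Their ends are their components over $i_\infty$. Their genera, and hence their collapsibility, are read off from dual graphs as above. If all pieces are collapsible, then $\widetilde D|_{D_{z'}}$ inherits pairs and markings as in Section \ref{subsec:adm}.

It also inherits a framing. Take a piece which becomes a leg, or a pair not attaching a tail. Cone off its unmarked and unpaired cycles, and glue along its pair, if it has one, using the angle. For $\bQ=\bP$ the result is the fundamental groupoid of an annulus. So its two remaining circles map to it by equivalences. The same holds for $\widehat\bP$, since completion preserves pushouts. These equivalences give an angle between the two ends, or transport the chosen object from the leg to the end.

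For a chain $\alpha$, define $\bQ(\alpha)$ by the product in \eqref{eq:stratum}, with $\bQ$ in place of $\FM$ and $E$. Let $\bX_p(\bQ)$ be the groupoid whose objects consist of a chain $\alpha$ of length $p$, an object of $\bQ(\alpha)$, and a decorated cover over its composite $z\in\bQ(A_0)$. We require that the pieces over the elements of $A_p$ are collapsible, and that the collapsed cover satisfies (F2). Morphisms are isomorphisms of all these data. Define $\bX_p^{fr}(\bQ)$ by including a framing.

Operad composition and collapsing give the face maps. The four operations of Section \ref{subsec:functoriality} apply to decorated covers word for word. For the fourth, objects of two cycles determine the angle which matches them. A cover which is trivial along $i_a$ descends uniquely when $a$ is forgotten, because forgetting $a$ cones off that circle. We obtain diagrams of groupoids $\bX^{fr}(\bQ)\to\bX(\bQ)$, with the same indexing category as $X$.

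\begin{proposition}\label{prop:intrinsic}
There are equivalences of diagrams
\[
X^{fr}\simeq B\bX^{fr}(\bP),\qquad (X^{fr})^\wedge\simeq B\bX^{fr}(\widehat\bP),
\]
and compatible equivalences without framings.
\end{proposition}

\begin{proof}
The construction is invariant under equivalences of operads, so we may replace $\bP$ by the fundamental groupoid of $E$. Given a point of $H(\alpha)$, take the real oriented blow-ups of the source and target, and glue along the angles at the nodes of the tree. The result is a finite cover of a planar surface with fundamental groupoid $D_z$, and it is decorated.

This defines a functor from the fundamental groupoid of $X_p$ to $\bX_p(\bP)$. Over each object of $\bP(\alpha)$ it is a bijection of finite sets, by covering space theory. For framings, note that the circle of orientation reversing isometries between two circles is equivalent to the space of homotopy equivalences of degree $-1$. So the functors are equivalences, with or without framings.

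They commute with the structure maps. This needs comment only for the framing produced by $d_0$. There the chain of spheres used in Section \ref{subsec:adm} becomes, after blow-up, a chain of cylinders. The annulus used above collapses onto this chain of cylinders, by a map which is the identity on the two boundary circles. The two rules therefore agree. All these identifications are induced by inclusions and collapses of surfaces, which compose. Hence they are coherent.

For the second equivalence, the fundamental groups of $X_p$ and $X_p^{fr}$ are good by (P2). It suffices to show that $\bX^{fr}_p(\widehat\bP)$ is the completion of $\bX^{fr}_p(\bP)$. A groupoid and its completion have the same finite covers, with the same cycles and dual graphs. So the decorated covers over $\bP(\alpha)$ and over $\widehat\bP(\alpha)$ form the same finite set. This proves the claim without framings.

The framings of a given cover form a connected groupoid with fundamental group $\ZZ^m$ in the discrete case and $\widehat\ZZ^m$ in the profinite case. The extension by $\ZZ^m$ remains exact after completion by (P2). The claim follows by comparing the two extensions.
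\end{proof}

Together with Theorem \ref{thm:precise}, this proves Theorem \ref{thm:colim}.

\subsection{Construction of the action}
The definition of $\bX^{fr}(\bQ)\to\bX(\bQ)$ uses only the operad structure of $\bQ$. The conditions imposed in it concern only degrees, numbers of components and labels of finite covers. So the construction is functorial for automorphisms of $\bQ$. By (GT1), the group $\GT$ acts on the morphism of diagrams $\bX^{fr}(\widehat\bP)\to\bX(\widehat\bP)$.

By Theorem \ref{thm:precise}, Proposition \ref{prop:intrinsic} and (P1), we have equivalences of profinite spaces
\begin{equation}\label{eq:completed}
\Mfr(\Gamma)^\wedge\simeq\hocolim_{\TT_\Gamma\times\Delta^{op}}B\bX^{fr}(\widehat\bP),\qquad
\Mbar(\Gamma)^\wedge\simeq\hocolim_{\TT_\Gamma\times\Delta^{op}}B\bX(\widehat\bP),
\end{equation}
natural in $\Gamma$. Hence $\GT$ acts on $(\Mfr)^\wedge\to\Mbar^\wedge$ as a morphism of functors on $\GG$. These functors are modular operads by the second part of (P1), since the moduli stacks have CW models with finitely many cells in each dimension. The variants in Remark \ref{rmk:variants} are also defined by conditions on dual graphs and labels. The first of them gives the action on $\M_{g,n}^\wedge$ and the equivariance of its map to $\Mbar_{g,n}^\wedge$.

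\subsection{Proof of Theorem \ref{thm:GT}(2)}
Let $\Gamma$ have one vertex, of genus zero, with set of legs $A$. Use the variant of Remark \ref{rmk:variants}(2). It defines the same action, because the comparison of diagrams is equivariant and induces an equivalence on colimits.

Take $I=J$ to be a singleton. Then $\bX_0^{fr}(\widehat\bP)$ contains the covers of degree one with the legs over distinct points. They form a $\GT$-stable component, equivalent to $\widehat\bP(A)\times S^A$ with its standard action. The map from this component to the colimit is equivariant. It is the completion of the usual map $\mathrm{Conf}_A(\CC)\times(S^1)^A\to\Mfr_{0,A}$, which is surjective on fundamental groups.

Dividing by the boundary twists, we see that the outer action on $\widehat\pi_1(\M_{0,A})$ is induced by the action on $\widehat\bP(A)$. The same argument without framings applies directly to $\M_{0,A}^\wedge$. Faithfulness follows from (GT1), taking $|A|=4$. \qed

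\section{Comparison with the Galois action}\label{sec:galois}

\subsection{Proof of Theorem \ref{thm:GT}(1)}
We first observe that the augmented diagram of Theorem \ref{thm:precise} is the Kato--Nakayama realization of a diagram over $\QQ$. The maps $\F\to\Mbar$ are algebraic, and $\F^{fr}$ corresponds to the log structure pulled back from $\Mbar$. The space $H(A)$ corresponds to an open substack of the stack of log admissible covers. The space $H(\alpha)$ corresponds to the preimage of a closed stratum of $\mathbb A^1[A_0]$, with the induced log structure. For $H^{fr}$ one adds the tangent lines at the legs, and the products of tangent lines at the framed pairs, with their zero sections. Let $\mathcal X_p$ and $\mathcal X_p^{fr}$ be the resulting quotient log stacks over $\QQ$.

The structure maps and augmentations are built from inclusions of strata, restriction of covers to components of the target, addition or removal of components of the source, gluing along sections, and stabilization. All of these are morphisms of log stacks over $\QQ$. In particular, when a chain is contracted, the log parameter of the resulting node or leg is the product of the parameters along the chain. This is the rule for angles in Section \ref{subsec:adm}.

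By (P3), the group $G_\QQ$ therefore acts on the completed diagrams. The equivalences \eqref{eq:completed} are equivariant for this action and the usual Galois action on their left sides. It remains to identify the action on the diagrams with the restriction of the action of $\GT$.

Since the completed spaces are $1$-types, this is a statement about Kummer \'etale fundamental groupoids. The functor of Proposition \ref{prop:intrinsic} has a purely algebraic description. By (GT2), a geometric log point of $\mathcal X_p^{fr}$ determines an object of $\widehat\bP(\alpha)$, up to equivalence of groupoids. The groupoid $D_z$ is the Kummer \'etale fundamental groupoid of its target curve, and its admissible cover is a finite cover of $D_z$. The cycles are the fundamental groupoids of the log points over the markings. The log parameter at a leg gives an object of its cycle. The log structure at a framed pair gives an equivalence of each of its two cycles with the groupoid of the log node, and hence an angle.

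This description commutes with automorphisms of $\overline\QQ$. So do the identifications which make the functor compatible with the structure maps, since they are induced by inclusions and contractions of log curves. Thus $(X^{fr})^\wedge\simeq B\bX^{fr}(\widehat\bP)$ is equivariant when $G_\QQ$ acts on the right through its action on $\widehat\bP$. By (GT2) that action is the restriction of the action of $\GT$. The same argument applies without framings and for smooth curves. This completes the proof of Theorem \ref{thm:GT}. \qed

\subsection{Proof of Corollary \ref{cor:tower}}
Take fundamental groupoids in Theorem \ref{thm:GT}. This gives a faithful action on the tower extending that of $G_\QQ$.

A boundary Dehn twist is the loop which rotates the direction at a leg. In $\bX_0^{fr}(\widehat\bP)$ it lies in the fundamental group of a cycle, which is a subgroup of $\pi_1S$. By (GT1), $\sigma$ raises it to the power $\lambda(\sigma)$. Every other Dehn twist is the image of a boundary twist under a gluing map, and the gluing maps are equivariant. \qed

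\subsection{Proof of Corollary \ref{cor:cohomology}}
A space and its completion have the same cohomology with coefficients in $\ZZ/\ell^k$. So everything except continuity follows from Theorem \ref{thm:GT}.

The groupoids $\bX_p(\widehat\bP)$ can be taken to have profinite sets of objects and morphisms. Then $\GT$ acts continuously on them, respecting the structure functors and their coherence isomorphisms. Their continuous $\ZZ/\ell^k$-cochains are thus discrete $\GT$-modules. Hence $\GT$ acts continuously on the cohomology of the colimit over any finite simplicial subset of the nerve of $\TT_\Gamma\times\Delta^{op}$.

These cohomology groups are finite, so their inverse limit is $H^j(\Mbar(\Gamma);\ZZ/\ell^k)$. That group is itself finite. It therefore embeds equivariantly in one of them, and the action on it is continuous. Passing to the limit over $k$ proves the claim for $\Mbar_{g,n}$. The proof for $\M_{g,n}$ is the same. \qed

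\end{document}
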